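# Maximal inequalities and weights in nonpositive curvature of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the centered Hardy–Littlewood maximal operator is of weak type $(1,1)$ on the universal cover of every closed manifold of nonpositive curvature, and on right-angled Artin groups, Coxeter groups and relatively hyperbolic groups. This follows from a Fefferman–Stein inequality for arbitrary weights. On symmetric spaces of noncompact type of every rank, we determine exactly which Orlicz maximal functions can appear in that inequality. On the same spaces we characterize the weights $w$ for which the maximal operator is bounded on $L^p(w)$.

## 1. Introduction

Manifolds carry their Riemannian volume and discrete spaces carry counting measure. Balls are closed. We write $A_rf(x)$ for the mean of $f$ over $B(x,r)$, and
$$Mf=\sup_{r>0}A_r|f|,\qquad M_sw=M(w^s)^{1/s}.$$

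### Known results

**Weak type $(1,1)$.** Stein and Wainger [SW] raised the problem of maximal inequalities in nonpositive curvature. Strömberg [St] proved weak type $(1,1)$ on symmetric spaces of noncompact type. It is also known on Damek–Ricci spaces [ADY], homogeneous trees [RT, NT], hyperbolic groups [FN], and Gromov hyperbolic spaces of purely exponential growth [CMS]. For certain products, see the references in [FN, §1.1].

The inequality can fail in pinched negative curvature [St, MPSV] and on solvable groups [F]. For right-angled Artin groups and Coxeter groups, Fujiwara and Nevo [FN] obtained an $L(\log L)^c$ estimate.

**Weights.** The Fefferman–Stein type inequality
$$w(\{Mf>\lambda\})\le \frac{C_s}{\lambda}\int |f|\,M_sw\qquad(s>1)$$
holds on regular rooted trees [ORS], real hyperbolic spaces [AO] and Damek–Ricci spaces [GRS]. In contrast with $\mathbb R^n$ [FS], it fails if $M_s$ is replaced by $M$ or by any iterate of $M$.

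Sufficient conditions for boundedness on $L^p(w)$ were given in [OR, AO, GRS]. The weights were recently characterized on regular rooted trees by Yang, Yuan and Zhang [YYZ], and on real hyperbolic spaces by Rana [R].

All these weighted results are in rank one. Ganguly, Rana and Sarkar [GRS] pose the higher rank case as an open problem.

### New results

A *Young function* is a convex increasing bijection $\Phi$ of $[0,\infty)$, normalized by $\Phi(1)=1$. Put
$$M_\Phi w(x)=\sup_{r>0}\inf\{\mu>0:A_r(\Phi(w/\mu))(x)\le1\},\qquad c_\Phi=1+\int_1^\infty\frac{dt}{\Phi(t)}.$$
By Jensen's inequality, $Mw\le M_\Phi w$.

**Theorem A.** *Let $X$ be one of the following.*

1. *The universal cover of a closed Riemannian manifold of nonpositive sectional curvature, for example any symmetric space of noncompact type.*
2. *A Damek–Ricci space.*
3. *A finitely generated right-angled Artin group or Coxeter group with its standard word metric, or a finitely generated non-elementary relatively hyperbolic group with any word metric.*

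*Then for every Young function with $c_\Phi<\infty$, every $w\ge0$, every $f$ and every $\lambda>0$,*
$$w(\{Mf>\lambda\})\le \frac{C_X\,c_\Phi}{\lambda}\int_X|f|\,M_\Phi w. \tag{1}$$
*In particular, $M$ is of weak type $(1,1)$.*

Interpolation with $L^\infty$ gives, for $1<p<\infty$,
$$\int_X (Mf)^pw\le C_{X,p}\,c_\Phi\int_X|f|^pM_\Phi w. \tag{2}$$

**Theorem B.** *Let $X$ be a symmetric space of noncompact type or a Damek–Ricci space. The best constant in (1) is comparable to $c_\Phi$. If $c_\Phi=\infty$, neither (1) nor (2) holds with any finite constant.*

Thus $L(\log L)^{1+\varepsilon}$ works, $L\log L$ does not, and the best constant for $M_s$ is comparable to $s/(s-1)$. This improves the known results even on the hyperbolic plane.

A *weight* is a locally integrable function that is positive almost everywhere. We write $w\in A_{p,\rm loc}$ if $w$ satisfies Muckenhoupt's $A_p$ condition on balls of radius at most $1$.

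**Theorem C.** *Let $X$ be a symmetric space of noncompact type, of any rank, or a Damek–Ricci space. For $1<p<\infty$ and a weight $w$, the following are equivalent.*

*(i) $M$ is bounded on $L^p(w)$.*

*(ii) $w\in A_{p,\rm loc}$, and $\|A_r\|_{L^p(w)\to L^p(w)}\le Ce^{-\varepsilon r}$ for some $C,\varepsilon>0$ and all $r\ge1$.*

*(iii) $w\in A_{p,\rm loc}$, and for some $C,\varepsilon>0$, all $r\ge1$ and all measurable $E,F$,*
$$\int_F(A_r1_E)\,w\le Ce^{-\varepsilon r}\,w(E)^{1/p}\,w(F)^{1/p'}.$$

*(iv) $w=uv^{1-p}$, where the weights $u,v$ satisfy $M_su\le Cu$ and $M_sv\le Cv$ for some $s>1$.*

Condition (iii) is the admissibility condition of [AO, GRS] with $\alpha=1$. So that condition is necessary and sufficient in every rank. For real hyperbolic spaces, the equivalence of (i)–(iii) is due to Rana [R]. We do not claim a higher rank version of the "two-layer" condition of [YYZ, R].

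By (iv), the class of weights is open in $p$ and is preserved by powers slightly larger than $1$. It is also invariant under the duality $(p,w)\mapsto(p',w^{1-p'})$.

### Method

The proof of Theorem A uses no estimate for intersections of balls, which was the obstruction in [GRS]. Section 2 derives (1) from a property (H) comparing balls of two different radii. Section 3 derives (H) from a structure that is stable under products. Section 4 verifies this structure for the building blocks and applies rank rigidity. Strömberg's maximal theorem is not used.

Throughout, $\lesssim$ and $\approx$ hide constants depending only on the space and on fixed structural data. In Section 6 they may also depend on $p$ and $w$. When $0<\delta\le1/2$, we absorb constants into factors $\delta^{-C}$.

## 2. A criterion for the endpoint inequality

Let $Y$ be an infinite countable metric space with $V(r):=\sup_y\#B(y,r)<\infty$. Call $Y$ *uniform* if $\#B(y,r)\approx V(r)$ and $V(r+1)\le\Lambda V(r)$ for some $\Lambda$, all $y$ and all $r\ge0$. For integers $r\ge 0$ set
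$$P_rf(x)=\frac1{V(r)}\sum_{y\in B(x,r)}f(y).$$
These operators are symmetric and satisfy $P_r1\le1$. If $Y$ is uniform, then $Mf\lesssim\sup_rP_r|f|$.

The property we need says that the smaller concentric balls are almost covered by an exponentially smaller set.

> **(H)** There are $C,\varepsilon>0$ with the following property. For all integers $0\le s<r$, all $0<\delta\le1/2$ and all finite $F\subset Y$, there is $\Omega\subset Y$ with $\#\Omega\le\delta^{-C}e^{-\varepsilon(r-s)}\#F$ such that, for every $y$,
> $$P_r1_F(y)>\delta\ \Longrightarrow\ P_s1_{Y\setminus\Omega}(y)\le\delta/2 .$$

**Proposition 1.** *If $Y$ is uniform and satisfies (H), then (1) holds on $Y$.*

The main step shows that a typical point of the support of $f$ matters at few radii.

**Lemma 2.** *Let $Y$ be as in Proposition 1 and let $f\ge0$ be finitely supported. Let $F_r$, $r\ge0$, be sets, all but finitely many of them empty, such that $\frac12<P_rf\le\Lambda$ on $F_r$. Put*
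$$n_k(y)=\#\{r:P_r1_{F_r}(y)>2^{-k}\}.$$
*Then $\sum_yf(y)n_k(y)\lesssim k\|f\|_1$ for every $k\ge1$.*

*Proof.* Let $m=\sum_r\#F_r$, which is finite. Fix $k$, and put $\delta=2^{-k}$ and $E_r=\{P_r1_{F_r}>\delta\}$.

For $s<r$, apply (H) to $F_r$. On $E_r\cap E_s$ we have $P_s1_{F_s\cap\Omega}>\delta/2$. By the symmetry of $P_s$,
$$\sum_{E_r\cap E_s}f\le\frac2\delta\sum_{F_s\cap\Omega}P_sf\le2\Lambda\,\delta^{-C-1}e^{-\varepsilon(r-s)}\#F_r .$$
For every integer $J\ge1$ we have $n_k\le J+\sum_{r-s\ge J}1_{E_r\cap E_s}$. To see this at a point $y$, consider the least $s$ with $y\in E_s$. Taking $J=C_1k$ with $C_1$ a large integer gives
$$\sum fn_k\le C_1k\|f\|_1+m/8. \tag{3}$$

Since $t\le\sum_{k\ge1}2^{1-k}1_{\{t>2^{-k}\}}$ for $0\le t\le1$, it follows that
$$\frac m2\le\sum_r\sum_{F_r}P_rf=\sum_yf(y)\sum_rP_r1_{F_r}(y)\le\sum_{k\ge1}2^{1-k}\sum fn_k\le4C_1\|f\|_1+\frac m4 .$$
Thus $m\le16C_1\|f\|_1$. Insert this in (3). ∎

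*Proof of Proposition 1.* Put $\psi(\delta)=\delta\,\Phi^{-1}(1/\delta)$ and $\psi(0)=0$. The function $\psi$ is nondecreasing because $\Phi^{-1}$ is concave. By Fubini's theorem,
$$\int_0^1\psi(\delta)\frac{d\delta}\delta=\int_0^\infty\frac{dt}{\max(1,\Phi(t))}=c_\Phi. \tag{4}$$
Hence $\sum_{k\ge0}\psi(2^{-k})\le3c_\Phi$.

If $\emptyset\ne Z\subset B(y,r)$ and $\mu>M_\Phi w(y)$, Jensen's inequality gives $\Phi\big(w(Z)/(\mu\#Z)\big)\le V(r)/\#Z$. Therefore
$$\frac{w(Z)}{V(r)}\le\psi\Big(\frac{\#Z}{V(r)}\Big)M_\Phi w(y). \tag{5}$$

By homogeneity and monotone convergence, it suffices to estimate $w(F)$ for $F=\{\sup_rP_rf>1\}$, with $f\ge0$ finitely supported. Let $F_r$ consist of the $x\in F$ for which $r$ is the largest integer with $P_rf(x)>1$. On $F_r$ we have $1<P_rf\le\Lambda P_{r+1}f\le\Lambda$. For $E\subset\operatorname{supp}f$ put
$$F_r(E)=\{x\in F_r:P_r(f1_E)(x)>1/2\}.$$

Suppose $E\neq\emptyset$, and apply Lemma 2 to $f1_E$ and the sets $F_r(E)$. With the corresponding counting functions $n_k$,
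$$\sum_r\psi\big(P_r1_{F_r(E)}(y)\big)\le\sum_{k\ge1}\big(\psi(2^{1-k})-\psi(2^{-k})\big)n_k(y).$$
The $f$-weighted mean of the right side over $E$ is at most a constant times
$$\sum_{k\ge1}k\big(\psi(2^{1-k})-\psi(2^{-k})\big)=\sum_{k\ge0}\psi(2^{-k})\le3c_\Phi.$$
So the left side is $\lesssim c_\Phi$ at some point of $E$.

Starting from $\operatorname{supp}f$, remove such a point repeatedly, as in the degeneracy ordering of a graph. This enumerates the support as $y_1,\dots,y_N$ so that, with $E_i=\{y_1,\dots,y_i\}$ and $Z_{i,r}=B(y_i,r)\cap F_r(E_i)$,
$$\sum_r\psi\big(\#Z_{i,r}/V(r)\big)\lesssim c_\Phi\qquad\text{for every } i. \tag{6}$$

Let $x\in F_r$. As $i$ runs from $0$ to $N$, the numbers $P_r(f1_{E_i})(x)$ increase from $0$ to a value greater than $1$. The increments at those $i$ for which the new value exceeds $1/2$ add up to at least $1/2$. That is,
$$\frac12\le\sum_i\frac{f(y_i)}{V(r)}1_{Z_{i,r}}(x).$$
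Multiply by $w(x)$ and sum over $x\in F_r$ and over $r$. By (5) and (6), $w(F)\lesssim c_\Phi\sum_if(y_i)M_\Phi w(y_i)$. ∎

A *net* is a uniformly separated subset that is $R_0$-dense for some $R_0$.

**Lemma 3.** *Let $X$ be a complete Riemannian manifold with cocompact isometry group. If a net $Y\subset X$ is uniform and satisfies (1), then (1) holds on $X$.*

*Proof.* For radii at most $1$, use the argument of [FS]. By the Vitali lemma, the level set is covered by balls $5B_j$, where the $B_j$ are disjoint and $\lambda|B_j|<\int_{B_j}|f|$. Local doubling gives $w(5B_j)\lesssim|B_j|\inf_{B_j}Mw$. Now sum over $j$.

For larger radii, partition $X$ into Borel cells $D_y$, $y\in Y$, with $B(y,a)\subset D_y\subset B(y,R_0)$ for a fixed $a>0$. Then $|D_y|\approx1$, and $|B(x,r)|\approx V(r)$ for $r\ge1$. Put $\tilde f(y)=\int_{D_y}|f|$, and let $\tilde w(y)$ be the mean of $w$ on $D_y$. For $x\in D_y$,
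$$\sup_{r\ge1}A_r|f|(x)\lesssim M\tilde f(y),\qquad M_\Phi\tilde w(y)\lesssim M_\Phi w(x).$$
The second bound uses Jensen's inequality on each cell, together with $\Phi(t/C)\le\Phi(t)/C$ for $C\geq 1$. Now apply (1) on $Y$. ∎

If $X$ is doubling, the first paragraph of this proof applies to all radii and gives (1).

## 3. Graded spaces

The following structure encodes a vector-valued distance.

**Definition.** A countable metric space $Y$ is *graded* if there exist

- a cone $\mathcal C=[0,\infty)^{n_1}\times\mathbb R^{n_2}\subset\mathbb R^n$,
- a norm $\nu$ and a linear form $\ell$ on $\mathbb R^n$,
- a map $\kappa:Y\times Y\to\mathcal V:=\mathcal C\cap\mathbb Z^n$,

and a constant $C$ such that the following hold, where $S_v(y)=\{x:\kappa(y,x)=v\}$.

**(G1)** $|d(y,x)-\nu(\kappa(y,x))|\le C$ for all $x,y$.

**(G2)** For $v\in\mathcal V$, we have $\#S_v(y)\le Ce^{\ell(v)}$ and $\#\{x:\nu(\kappa(y,x)-v)\le C\}\ge C^{-1}e^{\ell(v)}$.

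**(G3)** For all $u\in\mathbb Z^n$, $0<\delta\le1/2$ and finite $F\subset Y$, there is $\Omega\subset Y$ with $\#\Omega\le\delta^{-C}e^{\ell(u)}\#F$ such that, for all $y$ and all $v$ with $v,v+u\in\mathcal V$,
$$\#(F\cap S_v(y))>\delta e^{\ell(v)}\ \Longrightarrow\ \#(S_{v+u}(y)\setminus\Omega)\le\delta e^{\ell(v+u)}.$$

Put $\mathcal K=\{v\in\mathcal C:\nu(v)\le1\}$, and call $h=\max_{\mathcal K}\ell$ the *entropy*.

**Lemma 4.** *The $\ell^1$ or $\ell^2$ product of two graded spaces is graded. Its entropy is positive if that of either factor is.*

*Proof.* Take $\kappa=(\kappa_1,\kappa_2)$, $\ell=\ell_1+\ell_2$, and the corresponding product norm. Only (G3) needs proof. Let $C\ge1$ work for both factors, and put $\eta=\delta/(5C)$.

Apply (G3) in $Y_1$, with parameters $u_1,\eta$, to each slice $F^{x_2}=\{x_1:(x_1,x_2)\in F\}$. The resulting sets are the slices of a set $F'\subset Y_1\times Y_2$. Next apply (G3) in $Y_2$, with parameters $u_2,\eta$, to each slice $F'_{x_1}=\{x_2:(x_1,x_2)\in F'\}$. This gives $\Omega\subset Y_1\times Y_2$ with $\#\Omega\le\eta^{-2C}e^{\ell(u)}\#F$.

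Fix $y$ and $v$. Let $m_i$ be $e^{-\ell_i(v_i)}$ times counting measure on $S_{v_i}(y_i)$. Define $m_i'$ in the same way with $v_i+u_i$. All four measures have mass at most $C$.

Suppose $(m_1\otimes m_2)(F)>\delta$. Then $D=\{x_2:m_1(F^{x_2})>\eta\}$ satisfies $m_2(D)>4\eta$. For $x_2\in D$ we have $m_1'(Y_1\setminus (F')^{x_2})\le\eta$. By Fubini's theorem and Markov's inequality, all $x_1$ outside a set of $m_1'$-measure at most $2\eta$ satisfy
$$m_2(F'_{x_1})\ge m_2(D)/2>\eta.$$
For these $x_1$ we have $m_2'(Y_2\setminus\Omega_{x_1})\le\eta$. Hence $(m_1'\otimes m_2')(\Omega^c)\le3C\eta\le\delta$. ∎

**Proposition 5.** *A graded space of positive entropy is uniform and satisfies (H).*

*Proof.* **Volumes.** Let $Q=[0,1)^n$ and $I(R)=\int_{R\mathcal K}e^{\ell}$. Scaling gives $I(R+1)\le2^ne^hI(R)$ for $R\ge1$. By (G1) we can fix $c\ge1$ such that $\kappa(y,x)+Q\subset(r+c)\mathcal K$ whenever $d(y,x)\le r$.

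By (G1) and (G2), $\#B(y,r)$ lies between constant multiples of the sums of $e^{\ell(v)}$ over $\mathcal V\cap(r-C')\mathcal K$ and over $\mathcal V\cap(r+C')\mathcal K$, for a constant $C'$ and all $r\ge C'$. Comparing these sums with integrals over the cubes $v+Q$ gives $\#B(y,r)\approx I(r+c)$. For bounded $r$ both sides are $\approx1$. Thus $Y$ is uniform.

Consider the convex caps
$$\mathcal K(R,t)=\{v\in R\mathcal K:\ell(v)\ge hR-t\},\qquad \alpha(R)=|\mathcal K(R,1)|.$$
Choose $v_0\in\mathcal K$ with $\ell(v_0)=h$. Contracting towards $Rv_0$ by the factor $1/t$ shows that $|\mathcal K(R,t)|\le t^n\alpha(R)$ for $t\ge1$. Consequently
$$I(R)\approx e^{hR}\alpha(R),\qquad\int_{R\mathcal K\setminus\mathcal K(R,t)}e^\ell\lesssim e^{-t/2}I(R). \tag{7}$$
Convexity also gives
$$\mathcal K(S,t)+(R-S)v_0\subset\mathcal K(R,t)\qquad(S\le R). \tag{8}$$

**Construction of $\Omega$.** Fix $s<r$, $\delta$ and $F$. Put $R=r+c$, $S=s+c$, and $t=C_2\log(1/\delta)$ with $C_2$ large. For $j\in\{r,s\}$ let
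$$L_j=\{v\in\mathcal V:v+Q\subset\mathcal K(j+c,t)\}.$$
By (G2) and (7), there is a constant $C_0\geq1$ such that for all $y$,
$$\sum_{v\in L_j}e^{\ell(v)}\le C_0V(j),\qquad\#\{x\in B(y,j):\kappa(y,x)\notin L_j\}\le\frac\delta4V(j). \tag{9}$$

Put $\eta=\delta/(8C_0)$ and
$$D(y)=\{v\in L_r:\#(F\cap S_v(y))>\eta e^{\ell(v)}\}.$$
If $P_r1_F(y)>\delta$, then (9) gives $\delta V(r)\le\frac{3}{8}\delta V(r)+Ce^{hR}\#D(y)$. By (7), there is a constant $c_1>0$ such that, for these $y$,
$$\#D(y)\ge\tau:=c_1\delta\,\alpha(R). \tag{10}$$

Let $U=L_s-L_r$. Each $u\in U$ satisfies $\ell(u)\le t-h(r-s)$. By (8), the disjoint cubes $u+Q$, $u\in U$, lie in one translate of $\mathcal K(R,t)-\mathcal K(R,t)$. The Rogers–Shephard inequality $|K-K|\le4^n|K|$ for convex bodies therefore gives $\#U\le(4t)^n\alpha(R)$.

Let $\Omega_u$ be given by (G3) for $u,\eta,F$. Let $\Omega$ be the set of points that lie in $\Omega_u$ for at least $\tau/2$ values of $u\in U$. The factors $\alpha(R)$ cancel, and we get
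$$\#\Omega\le\frac2\tau\sum_{u\in U}\#\Omega_u\lesssim\delta^{-1}t^n\eta^{-C}e^{t-h(r-s)}\#F\le\delta^{-C'}e^{-h(r-s)}\#F .$$

**Covering.** Suppose $P_r1_F(y)>\delta$ and $v'\in L_s$. For each $v\in D(y)$, (G3) gives
$$\#(S_{v'}(y)\setminus\Omega_{v'-v})\le\eta e^{\ell(v')}.$$
By (10), a point outside $\Omega$ lies outside $\Omega_{v'-v}$ for at least half of the $v\in D(y)$. Hence $\#(S_{v'}(y)\setminus\Omega)\le2\eta e^{\ell(v')}$. Summing over $v'\in L_s$ and using (9), we obtain
$$\#(B(y,s)\setminus\Omega)\le(\delta/4+2\eta C_0)V(s)=\delta V(s)/2.\qquad∎$$

## 4. The building blocks and the proof of Theorem A

### 4.1. Flat factors

Suppose $\pi:Y\to\mathbb Z^n$ is onto, has fibres of bounded cardinality, and satisfies $d(y,x)=\nu(\pi x-\pi y)+O(1)$ for a norm $\nu$. Then $Y$ is graded: take $\mathcal C=\mathbb R^n$, $\ell=0$, $\kappa(y,x)=\pi x-\pi y$ and $\Omega=\pi^{-1}(\pi F+u)$.

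This covers $\mathbb Z^n$ with any norm, and finite spaces ($n=0$). It also covers affine Coxeter groups, because the word length of the translation by $\lambda$ is the norm $\sum_{\alpha>0}|\alpha(\lambda)|$.

### 4.2. Rank one factors

A closed subset of a proper geodesic space is *$D$-contracting* if every geodesic at distance at least $D$ from it has nearest point projection of diameter at most $D$. An isometry $g$ is *contracting* if $j\mapsto g^jo$ is a quasi-isometric embedding of $\mathbb Z$ with contracting image.

Let $\Gamma$ be a group that is not virtually cyclic. Suppose it acts properly, cocompactly and isometrically on a proper geodesic space $Z$, with a contracting element $g$. We use three facts from [Y].

- **Growth** [Y, Theorem B]. The number of points of $\Gamma o$ in $B(o,r)$ is $\approx e^{hr}$, with $h>0$.
- **Barriers** [Y, Theorem C and the remark following it]. For every sufficiently large $M_0$ there is $\epsilon_0$ with the following property. Say that a geodesic has a *$g'$-barrier* if it passes within $\epsilon_0$ of both $\gamma o$ and $\gamma g'o$ for some $\gamma\in\Gamma$. Fix $g'\in\Gamma$, and consider the set of $\gamma'\in\Gamma$ such that some geodesic from $B(o,M_0)$ to $B(\gamma'o,M_0)$ has no $g'$-barrier. This set has exponential growth rate less than $h$.
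- **Segments** [Y, §2]. Geodesic segments with both endpoints within $\epsilon_0$ of $\langle g\rangle o$ are $D$-contracting, with $D$ independent of the segment. This combines quasiconvexity with the stability of contraction under subpaths and bounded perturbations.

**Proposition 6.** *In each of the following cases, $Y$ is graded with positive entropy.*

*(a) $Y=\Gamma o\subset Z$, with $\Gamma$ and $Z$ as above.*

*(b) $Y$ is a net in a Gromov hyperbolic geodesic space $Z$, and $\#B(y,r)\approx e^{hr}$ with $h>0$.*

*Proof.* Choose a geodesic between each pair of points, and fix $z\in Y$. We first show that, for some $\varepsilon>0$,
$$\#\{x\in Y\cap B(y,r):d(y,[z,x])>t\}\lesssim e^{hr-\varepsilon t}. \tag{11}$$

In case (a), take $M_0$ larger than the covering radius of $Y$, and let $D$ be as above. In case (b), let $D$ be the slim triangles constant. We may assume $t>2D$. Every $x$ counted in (11) has $d(y,x)>t$. Let $\sigma_x$ be the part of $[y,x]$ at distance between $t/4$ and $t/2$ from $y$. It stays more than $D$ away from $[z,x]$.

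Suppose first that $\sigma_x$ comes within $D$ of $[z,y]$. Then, for some integer $j\ge t/4-D-1$, the point $x$ is within $r-j+2D+1$ of the point of $[z,y]$ at distance $j$ from $y$. Summing over $j$, there are $\lesssim e^{h(r-t/4)}$ such $x$. In case (b) this accounts for all $x$.

In case (a), suppose instead that $\sigma_x$ stays more than $D$ away from $[z,y]$. Fix $N$ with $d(o,g^No)>2D+2\epsilon_0$. We claim that $\sigma_x$ has no $g^N$-barrier. Otherwise it contains a $D$-contracting subsegment of length greater than $2D$, and $y$ and $x$ project to its two endpoints. But the projections of $[z,y]$ and $[z,x]$ each have diameter at most $D$, which is a contradiction.

Choose orbit points within $M_0$ of the two ends of $\sigma_x$. There are $\lesssim e^{ht/4}$ choices for the first. Given the first, there are $\lesssim e^{h't/4}$ choices for the second, for a fixed $h'<h$. Given the second, there are $\lesssim e^{h(r-t/2)}$ choices for $x$. This proves (11).

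Now take $\mathcal C=[0,\infty)$, $\nu=|\cdot|$, $\kappa=\lfloor d\rfloor$ and $\ell(v)=hv$. Properties (G1) and (G2) follow from $\#B(y,r)\approx e^{hr}$. For (G3), define the *core*
$$S_v^*(y)=\{x\in S_v(y):d(y,[z,x])\le t\}.$$
By (11), we can take $t\approx\log(1/\delta)$ so that $\#(S_v(y)\setminus S_v^*(y))\le\delta e^{hv}/2$.

There are finitely many pairs $(y,v)$ with $\#(F\cap S_v(y))>\delta e^{hv}$. Go through them in order of decreasing $v$. Select a pair if its core is disjoint from the cores already selected. Then
$$\sum_{\rm selected}e^{hv}\le2\delta^{-1}\#F.$$

The core of any pair $(y',v')$ shares a point $x$ with the core of a selected pair $(y,v)$ with $v\ge v'$. Both $y$ and $y'$ are within $t$ of $[z,x]$, so
$$d(y,y')\le|d(y,x)-d(y',x)|+4t\le v-v'+4t+1.$$
Hence $S_{v'+u}(y')\subset B(y,v+u+4t+2)$. Let $\Omega$ be the union of these balls over the selected pairs with $v+u\ge0$. Then $\#\Omega\lesssim e^{4ht}\delta^{-1}e^{hu}\#F$, as required. ∎

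### 4.3. Symmetric spaces

The use of a multiparameter maximal function on $\bar N$ below is inspired by Ionescu's work [I] on the uncentered operator.

**Proposition 7.** *Every net $Y$ in a symmetric space $X=G/K$ of noncompact type is graded with positive entropy.*

*Proof.* Take $G$ adjoint, with Iwasawa decomposition $G=KAN$ and opposite nilpotent group $\bar N$. Write $o=eK$ and $a_H=\exp H$. Let $\rho$ be the half-sum of the positive roots, counted with multiplicity.

Use the simple roots as coordinates on $\mathfrak a$, so that the closed positive chamber is $\mathcal C=[0,\infty)^n$. Put $\nu(H)=|H|=d(o,a_Ho)$ and $\ell=2\rho$. Each pair $(y,x)$ equals $(go,ga_Ho)$ for some $g\in G$ and a unique $H\in\mathcal C$. This $H$ is $1$-Lipschitz in each of the two points. Let $\kappa(y,x)$ be its coordinatewise integer part. Then (G1) is clear.

The volume density in polar coordinates is $\lesssim e^{2\rho(H)}$, and it is $\approx e^{2\rho(H)}$ when all coordinates of $H$ are at least $1$. This gives (G2). It also gives a constant $c$ such that, for $y=so$ and $E\subset Y$,
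$$\#(E\cap S_v(y))\lesssim e^{2\rho(v)}\,\big|\{k\in K:d(ska_vo,E)\le c\}\big|. \tag{12}$$
Indeed, balls of a fixed small radius about the points of $E\cap S_v(y)$ are disjoint. They consist of points $ska_Ho$ with $|H-v|\lesssim1$, and we integrate in polar coordinates.

**Boxes in $\bar N$.** Choose a basis $E_1,\dots,E_m$ of $\bar{\mathfrak n}$ consisting of root vectors, ordered by height. The map $\tau\mapsto\prod_i\exp(\tau_iE_i)$ is polynomial, has a polynomial inverse, and carries Lebesgue measure to Haar measure [CoG, §1.2].

A *box* is the image of a set $\prod_i[-T_i,T_i]$. Let $R_T$ be the box with all $T_i=T$. Conjugation by $A$ maps boxes to boxes, and $a_HR_1a_{-H}\subset R_1$ for $H\in\mathcal C$. For $T\ge2$, polynomiality gives
$$\sup_{\bar n\in R_T}d(o,\bar no)\lesssim\log T,\qquad(R_TR_1)^{-1}R_T\subset R_{T^C}. \tag{13}$$

Write $\bar n=k(\bar n)a_{H(\bar n)}n$ and $\Pi(\bar n)=e^{-2\rho(H(\bar n))}$. We use three classical facts [H, Ch. I §5 and Ch. IV §6].

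- With suitably normalized Haar measure, $\int_K\varphi\,dk=\int_{\bar N}\varphi(k(\bar n))\Pi(\bar n)\,d\bar n$ whenever $\varphi$ is right invariant under the centralizer of $A$ in $K$.
- $H(\bar n)$ lies in the cone dual to $\mathcal C$. Hence $\Pi\le1$ and $|H(\bar n)|\lesssim\rho(H(\bar n))$.
- $\int_{\bar N}\Pi^{3/4}<\infty$, by the convergence of the $\mathbf c$-function integral.

In a suitable basis, $K$ is orthogonal, $A$ is diagonal, and $N$ and $\bar N$ are upper and lower unitriangular. Then $k(\bar n)=\bar n\cdot(n^{-1}a_{-H(\bar n)})$ is an LU factorization. So each entry of $\bar n$ is a minor of $k(\bar n)$ divided by a product of diagonal entries of $a_{-H(\bar n)}$. Thus $\|\bar n\|\lesssim\Pi(\bar n)^{-C}$. It follows that $\Pi\lesssim T^{-4\varepsilon}$ outside $R_T$ for some $\varepsilon>0$. Therefore
$$\int_{\bar N\setminus R_T}\Pi\lesssim T^{-\varepsilon}. \tag{14}$$

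For $H\in\mathcal C$, the rays $k(\bar n)a_{tH}o$ and $\bar na_{tH}o$ stay at bounded distance, since $k(\bar n)^{-1}\bar n\in AN$. Their distance is convex in $t$, so it is nonincreasing. Hence
$$d(k(\bar n)a_Ho,\bar na_Ho)\le d(o,\bar no). \tag{15}$$

Identify $X$ with the group $\bar NA$. The volume element at $\bar na_H$ is a constant multiple of $e^{2\rho(H)}d\bar n\,dH$. Right multiplication by $\bar N$ preserves volume, and right multiplication by $a_u$ multiplies it by $e^{2\rho(u)}$. Define
$$\mathcal M\varphi(x)=\sup_{R\text{ a box}}\frac1{|R|}\int_R|\varphi(x\bar n)|\,d\bar n .$$
This operator is dominated by the composition of the one-dimensional maximal operators of the $m$ volume preserving flows $x\mapsto x\exp(\tau E_i)$. So it is bounded on $L^2(X)$.

**Proof of (G3).** Fix $u,\delta,F$. By (14), choose $T=\delta^{-C}$ so that $\int_{\bar N\setminus R_T}\Pi\le c_0\delta$, where $c_0$ is small compared with the constant in (12). Put
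$$L=c+\sup_{\bar n\in R_T}d(o,\bar no)\lesssim\log(1/\delta),\qquad F^*=\{x\in X:d(x,F)\le L+1\}.$$
Then $|F^*|\le\delta^{-C}\#F$. Let $W=\{\mathcal M1_{F^*}>\delta^{C_3}\}$, where $C_3$ is a large constant fixed below. The $L^2$ bound gives $|W|\le\delta^{-C}\#F$.

Let $\mathcal O=R_1\{a_H:|H|\le1\}$, and define
$$\Omega=\{x\in Y:\ z\mathcal O\subset Wa_u\text{ for some }z\in\bar NA\text{ with }d(x,z)\le L\}.$$
For $x\in\Omega$, the ball $B(x,L+\operatorname{diam}\mathcal O)$ meets $Wa_u$ in volume at least $|\mathcal O|$. These balls overlap at most $\delta^{-C}$ times. Hence
$$\#\Omega\le\delta^{-C}|Wa_u|\le\delta^{-C'}e^{2\rho(u)}\#F.$$

Now suppose that $y=so$ with $s\in\bar NA$, that $v,v+u\in\mathcal V$, and that $\#(F\cap S_v(y))>\delta e^{2\rho(v)}$. By (12), (15), the choice of $T$, and $\Pi\le1$, the set
$$\Sigma=\{\bar n\in R_T:d(s\bar na_v,F)\le L\}$$
has Haar measure $\gtrsim\delta$.

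Let $x=s\bar n_1a_H$ with $\bar n_1\in R_TR_1$ and $|H-v|\le1$. For $\bar n\in\Sigma$,
$$x\cdot a_{-H}(\bar n_1^{-1}\bar n)a_H=s\bar na_H\in F^*.$$
Average over the box $a_{-H}R_{T^C}a_H$ and use (13). This gives $\mathcal M1_{F^*}(x)\ge|\Sigma|/|R_{T^C}|$, which exceeds $\delta^{C_3}$ if $C_3$ is large. So all such $x$ lie in $W$.

Since $a_{v+u}R_1a_{-v-u}\subset R_1$, it follows that $s\bar na_{v+u}\mathcal O\subset Wa_u$ for every $\bar n\in R_T$. By (15), every point of $Y$ within distance $c$ of $sk(\bar n)a_{v+u}o$, with $\bar n\in R_T$, belongs to $\Omega$. Finally, apply (12) to $E=Y\setminus\Omega$:
$$\#(S_{v+u}(y)\setminus\Omega)\le Ce^{2\rho(v+u)}\int_{\bar N\setminus R_T}\Pi\le\delta e^{2\rho(v+u)}.\qquad∎$$

### 4.4. Proof of Theorem A

We show that $X$, or a net in $X$, is a product of the spaces in §§4.1–4.3. If all factors are flat, then $X$ is doubling and (1) is classical. Otherwise Lemma 4 and Propositions 5 and 1 give (1) on the product. Lemma 3 then passes from nets to manifolds.

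**Universal covers.** The isometry group of each de Rham factor of $X$ is cocompact and satisfies the duality condition of Chen and Eberlein. Let $X_i$ be a non-flat irreducible factor that is not symmetric.

Its isometry group $\Gamma_i$ is discrete, by Eberlein [E, §4]. The space $X_i$ has rank one, by the rank rigidity theorem of Ballmann and Burns–Spatzier in the form proved in [EH] and [B, Ch. IV]. So $\Gamma_i$ contains an isometry with an axis that bounds no flat half-plane [B, Ch. III §3]. Such an isometry is contracting [BF, Theorem 5.4]. The group $\Gamma_i$ is not virtually cyclic, because $X_i$ has one end.

Thus Proposition 6(a) applies to $X_i$. The symmetric factors are covered by Proposition 7, and the Euclidean factor by §4.1. Take the $\ell^2$ product of the nets.

**Damek–Ricci spaces.** These are Gromov hyperbolic and have purely exponential volume growth [GRS, §2]. Proposition 6(b) applies.

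**Groups.** With its standard word metric, a right-angled Artin group or Coxeter group is the $\ell^1$ product of its irreducible factors. The cyclic, finite and affine factors are covered by §4.1. Every other factor is not virtually cyclic and has a contracting element in its standard Cayley graph [CG, §5]. A non-elementary relatively hyperbolic group has a contracting element in each of its Cayley graphs, by work of Gerasimov and Potyagailo; see [Y, §1.1]. Proposition 6(a) applies in these cases. ∎

## 5. Proof of Theorem B

In this section and the next, $X$ is a symmetric space of noncompact type or a Damek–Ricci space. We use the following standard structure [H, St, ADY].

- $X$ is a solvable group $N\rtimes A$ with a left invariant metric. We have $\mathfrak n\perp\mathfrak a$, and some $H_0\in\mathfrak a$ satisfies $\langle[H_0,\xi],\xi\rangle\ge|\xi|^2$ for all $\xi\in\mathfrak n$.
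- The projection $b:X\to\mathfrak a$, equal to $H$ on $Na_H$, is a $1$-Lipschitz homomorphism.
- Volume is $e^{-2\rho(H)}$ times the product of Haar measures on $N$ and $\mathfrak a$, where $2\rho(H)=\operatorname{tr}(\operatorname{ad}H|_{\mathfrak n})$.
- Any two points lie in a totally geodesic flat of dimension $n=\dim\mathfrak a$.

With $h=2|\rho|$, a ball $B_r$ of radius $r\ge1$ has volume
$$|B_r|\approx r^{(n-1)/2}e^{hr}. \tag{16}$$

Put $\beta=\rho(b)/|\rho|$. Inversion preserves $B(e,r)$ and transforms $dx$ into $e^{h\beta(x)}dx$. Since $\beta$ is a homomorphism, it follows that
$$A_r(e^{h\beta})=e^{h\beta}. \tag{17}$$

For $r\ge2$, consider the points $ma_H$ with $m\in N$, $d(e,m)\le1$, $|H|\le r-1$ and $\beta(a_H)\le2-r$. They fill a set of volume $\gtrsim r^{(n-1)/2}e^{hr}$. Thus
$$|B(e,r)\cap\{-r\le\beta\le2-r\}|\gtrsim|B_r|. \tag{18}$$

The group $S_0=\ker\beta$ is solvable and unimodular. Let $a(t)$ be the unit speed one-parameter subgroup of $A$ in the direction of $\rho$. In the coordinates $x=s\,a(t)$, with $s\in S_0$, we have $\beta(x)=t$ and $dx=e^{-ht}ds\,dt$.

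Fix $J>2$. Choose a compact set $Q_J\subset S_0$ containing the $S_0$-coordinates of all points of the balls $B(a(t),t)$, $2\le t\le J$. Since $S_0$ is amenable and unimodular, there is a compact $E\subset S_0$ of positive measure with $|EQ_J|\le2|E|$. Set
$$f=1_{\{s\,a(t):\ s\in EQ_J,\ 0\le t\le2\}},\qquad w=\Phi^{-1}(e^{h\beta}).$$

By (17) and the convexity of $\Phi$, we have $M_\Phi w\le e^{2h}$ on the support of $f$. So $\int f^pM_\Phi w\lesssim|E|$ for every $p\ge1$.

By (18), there is $c>0$, depending only on $X$, such that $Mf(s\,a(t))>c$ for $s\in E$ and $2\le t\le J$. Therefore
$$w(\{Mf>c\})\ge|E|\int_2^J\psi(e^{-ht})\,dt.$$
Since $\psi(e^{-2h}\delta)\ge e^{-2h}\psi(\delta)$, formula (4) gives $\int_2^\infty\psi(e^{-ht})\,dt\gtrsim c_\Phi$. This also holds when $c_\Phi=\infty$. Letting $J\to\infty$ proves the lower bound and the failure of (1) and (2) when $c_\Phi=\infty$. The upper bound is Theorem A. ∎

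## 6. Proof of Theorem C

Since $X$ has bounded geometry, the classical theory of weights applies at bounded scales. The condition $w\in A_{p,\rm loc}$ is necessary for (i), and it is sufficient for the boundedness of $M^0f=\sup_{r\le1}A_r|f|$. It implies a reverse Hölder inequality on balls of radius at most $1$, and it implies $w\in A_{p_0,\rm loc}$ for some $p_0\in(1,p)$.

Unmarked norms refer to $L^p(w)$. Inequalities between integral operators are inequalities between their kernels.

### (i) implies (ii)

In rank one, [YYZ] and [R] obtain decay from the semigroup laws of ancestor and descendant averages. Here we use instead a family of tilted averages, indexed by the unit vectors $\theta\in\mathfrak a$:
$$A_r^\theta(x,y)=A_r(x,y)\,e^{\langle\theta,\,b(x)-b(y)\rangle-r}\le A_r(x,y).$$
All estimates below are uniform in $\theta$.

**Step 1: summability.** Let $L_i=\{i\le\langle\theta,b\rangle<i+1\}$ for $i\in\mathbb Z$. For $f\ge0$ and integers $r\ge1$, the Lipschitz property of $b$ gives
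$$A_r^\theta f\le\sum_{j\ge0}e^{1-j}g_{r,j},\qquad g_{r,j}=\sum_i1_{L_{i+r-j}}\,M(f1_{L_i}).$$
The sets $L_i$ are disjoint. So, for each $j$,
$$\sum_r\|g_{r,j}\|^p=\sum_i\sum_r\int_{L_{i+r-j}}M(f1_{L_i})^pw\le\sum_i\|M(f1_{L_i})\|^p\lesssim\|f\|^p.$$
By Minkowski's inequality,
$$\sum_{r\ge1}\|A_r^\theta f\|^p\lesssim\|f\|^p. \tag{19}$$

**Step 2: the tilted averages decay.** Let $r,s\ge1$ and $d(x,y)\le r+s$. Choose $z\in[x,y]$ with $d(x,z)\le r$ and $d(z,y)\le s$. In an $n$-dimensional flat containing $x$ and $y$, take the $(n-1)$-disc of radius $\min(r,s)^{1/2}$ that is centered at $z$ and orthogonal to $[x,y]$.

The $1$-neighbourhood of this disc lies in $B(x,r+2)\cap B(y,s+2)$, and it has volume $\gtrsim\min(r,s)^{(n-1)/2}$. By (16), this gives $A_{r+s}\lesssim A_{r+2}A_{s+2}$. The tilting factors multiply under composition, so $T_r:=A^\theta_{r+4}$ satisfies
$$T_{r+s}\le C_4T_rT_s\qquad(r,s=0,1,2,\dots). \tag{20}$$

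We now argue as in the Datko–Pazy theorem. Since $\sup_r\|T_r\|\le\|M\|$, inequality (20) gives $\|T_Rf\|\lesssim\|T_sf\|$ for $0\le s\le R$ and $f\ge0$. Sum the $p$-th powers over $s$ and use (19). This yields $\|T_R\|\lesssim R^{-1/p}$.

Choose $R$ with $C_4\|T_R\|\le1/2$ for all $\theta$, and iterate (20). For some $\varepsilon\in(0,h)$ we obtain
$$\|A_r^\theta\|\lesssim e^{-\varepsilon r}\qquad(r=4,5,\dots). \tag{21}$$

**Step 3: every long geodesic has a piece almost parallel to $\mathfrak a$.** Let $\gamma$ be a unit speed geodesic. Write $\gamma^{-1}\gamma'=H+\xi$, with $H(t)\in\mathfrak a$ and $\xi(t)\in\mathfrak n$. Then $(b\circ\gamma)'=H$ and $|H|^2+|\xi|^2=1$. By Koszul's formula, the geodesic equation gives
$$\langle H',Z\rangle=-\langle[Z,\xi],\xi\rangle\qquad(Z\in\mathfrak a).$$
Thus $|H'|\lesssim|\xi|^2$. Taking $Z=H_0$ also gives $\int_{\mathbb R}|\xi|^2dt\le2|H_0|$.

Put $\eta=\varepsilon/4$, and fix a finite $\eta$-dense subset $\Theta$ of the unit sphere of $\mathfrak a$. Let $q$ be a large integer, depending only on $X$ and $\eta$.

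Suppose $q(m-1)<d(x,y)\le qm$ for an integer $m\ge2$. Cut the geodesic from $y$ to $x$ into $q$ equal pieces. Their common length lies in $(m-1,m]$. On one piece, $\int|\xi|^2\le2|H_0|/q$. On that piece $H$ oscillates by $O(1/q)$, and $|H|=1-O(1/q)$ at some point. For $q$ large, there is therefore $\theta\in\Theta$ with $|H-\theta|\le2\eta$ throughout the piece. Along it, $\langle\theta,b\rangle$ increases by at least $(1-2\eta)(m-1)$.

Integrating over the unit balls about the $q-1$ division points, we obtain the kernel inequality
$$1_{\{q(m-1)<d\le qm\}}\lesssim|B_{m+2}|^q\,e^{2\eta m}\sum_{\theta\in\Theta}\sum_{i=0}^{q-1}(A_{m+2})^i\,A_{m+2}^\theta\,(A_{m+2})^{q-1-i}.$$
By (16) and (21), the operator with the kernel on the left has norm $\lesssim m^Ce^{hqm-\varepsilon m/2}$. The operator with kernel $1_{\{d\le q\}}$ is bounded by (i). Sum over the shells and divide by $|B_{qm}|\gtrsim e^{hqm}$. This gives
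$$\|A_{qm}\|\lesssim m^Ce^{-\varepsilon m/2}.$$
Since $A_r\lesssim A_{q\lceil r/q\rceil}$ for $r\ge1$, condition (ii) follows.

### (ii) implies (i) and (iii)

For (i), use $Mf\lesssim M^0f+\sum_{r=1}^\infty A_r|f|$. For (iii), use Hölder's inequality.

### (iii) implies (ii)

By (iii), $A_r$ has restricted weak type $(p,p)$ with constant $\lesssim e^{-\varepsilon r}$. Interpolation with $L^\infty$ gives, for every $p_1>p$,
$$\|A_r\|_{L^{p_1}(w)\to L^{p_1}(w)}\le C_{p_1}e^{-\varepsilon rp/p_1}.$$

For integers $r\ge1$, subdividing geodesics gives $A_r\le C^r(A_1)^{2r}$. Since $w\in A_{p_0,\rm loc}$, the norm of $A_r$ on $L^{p_0}(w)$ is at most $e^{Cr}$.

Now apply Riesz–Thorin interpolation between $p_0$ and $p_1$. The interpolation weight of the endpoint $p_0$ tends to zero as $p_1\downarrow p$. For $p_1$ close to $p$, we therefore get exponential decay on $L^p(w)$.

### (ii) implies (iv)

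Put $\mathcal Tf=M^0f+\sum_{r=1}^\infty e^{\varepsilon r/2}A_r|f|$. This operator is bounded on $L^p(w)$. It is also bounded on $L^{p'}(w^{1-p'})$, because $A_r$ is symmetric and $w^{1-p'}\in A_{p',\rm loc}$.

We use the algorithm of Coifman, Jones and Rubio de Francia [CJR]. The operator
$$\mathcal Sg=\big(w^{1/p}\,\mathcal T(|g|^{p'}w^{-1/p})\big)^{1/p'}+\big(w^{-1/p}\,\mathcal T(|g|^pw^{1/p})\big)^{1/p}$$
is bounded on unweighted $L^{pp'}$, with norm $C_5$, say. It is sublinear by Minkowski's inequality.

Take a positive $g_0\in L^{pp'}$ and put $g=\sum_{k\ge0}(2C_5)^{-k}\mathcal S^kg_0$. Then $\mathcal Sg\le2C_5g$. So $u=g^pw^{1/p}$ and $v=g^{p'}w^{-1/p}$ satisfy
$$w=uv^{1-p},\qquad\mathcal Tu\lesssim u,\qquad\mathcal Tv\lesssim v.$$

In particular, $u$ is a local Muckenhoupt $A_1$ weight. For $s>1$ close to $1$, the local reverse Hölder inequality gives $M^0(u^s)\lesssim u^s$ and $A_1(u^s)\lesssim(A_1u)^s$.

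Let $r\ge1$ be an integer. On $B(x,r+1)$ we have $A_1u\lesssim|B_{r+2}|A_{r+2}u(x)\lesssim e^{Cr}u(x)$. Hence
$$A_r(u^s)(x)\lesssim A_{r+1}\big((A_1u)^s\big)(x)\lesssim\big(e^{Cr}u(x)\big)^{s-1}A_{r+2}u(x)\lesssim e^{C(s-1)r-\varepsilon r/2}\,u(x)^s.$$
For $s$ close enough to $1$, this proves $M_su\lesssim u$. The same argument applies to $v$.

### (iv) implies (ii)

Both $u$ and $v$ are local Muckenhoupt $A_1$ weights, so $w\in A_{p,\rm loc}$. For $f\ge0$, Hölder's inequality and $A_r(v^s)\lesssim v^s$ give
$$(A_rf)^p\lesssim v^{s(p-1)}A_r\big(f^pv^{s(1-p)}\big).$$
Multiply by $w^s=u^sv^{s(1-p)}$ and integrate. Since $A_r$ is symmetric and $A_r(u^s)\lesssim u^s$, the operators $A_r$ are uniformly bounded on $L^p(w^s)$.

On unweighted $L^p$ their norms decay exponentially, by (2) and the implication (i)⇒(ii) with $w=1$. Stein–Weiss interpolation between the weights $1$ and $w^s$ gives (ii). ∎
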